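\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mdframed}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{algorithm}[theorem]{Algorithm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\one}{\boldsymbol{1}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\Normal}{\mathcal{N}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{On the Exact Approximability of Max-$k$-CSP\\ over Every Alphabet}
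\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study constraint satisfaction problems of arity $k$ over an alphabet of size $d$. For every $d\ge2$ and $k\ge9$, we give a polynomial time algorithm with approximation ratio $(k(d-1)+1)/d^k$. The best previous guarantees were $k/2^k$ for $d=2$, due to Bakshi, and $\Omega(kd/d^k)$ for $k=\Omega(\log d)$, due to Makarychev and Makarychev. Under the Unique Games Conjecture, our ratio is exactly optimal whenever $k\equiv1\pmod d$. For the other arities, a second algorithm shows that the threshold is $(k(d-1)+1+\ell(d-\ell)+O_d(1/k))/d^k$, where $\ell=(k-1)\bmod d$. Both algorithms choose the value of a variable by a Gaussian walk down a Huffman tree, and both are analyzed by lower bounds on the Gaussian measure of a box.
\end{abstract}

\section{Introduction}

In Max-$k$-CSP over an alphabet of size $d$, each variable takes one of $d$ values, each constraint is an arbitrary predicate on at most $k$ variables, and we want to satisfy as many constraints as possible. The approximability of this problem measures the best ratio of soundness to completeness in a proof system that reads $k$ symbols. Raghavendra~\cite{Rag} showed that under Khot's Unique Games Conjecture (UGC)~\cite{Khot}, the optimal ratio equals the integrality gap of a semidefinite program (SDP). His theorem does not say what this number is.

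A random assignment gives the ratio $d^{-k}$. In the Boolean case, Charikar, Makarychev and Makarychev~\cite{CMM} obtained $0.44k/2^k$, and Makarychev and Makarychev~\cite{MM} raised the constant to about $0.626$. Using a Gaussian inequality of Mulgund~\cite{Mul}, Makarychev~\cite{Mak} recently proved the ratio $(1-o(1))k/2^k$, and Bakshi~\cite{Bak} independently proved the ratio $k/2^k$ for all $k\ge10$. For larger alphabets, the known ratios are $\Omega(kd/d^k)$ when $k=\Omega(\log d)$~\cite{MM}, and $\Omega(d\log d/d^k)$ when $k$ is fixed~\cite{MNT15}.

The matching hardness results come from pairwise independence. Under UGC, Austrin and Mossel~\cite{AM} ruled out ratios above $(k(d-1)+1)/d^k$ when $d$ is a prime power and $k=(d^s-1)/(d-1)$, and Chan~\cite{Chan} removed the conjecture in this case. H\aa stad proved UG-hardness $O(kd/d^k)$ for all $k\ge d$ (see~\cite{MM}). For $d=2$, De and Mossel~\cite{DM} obtained $(k+1)/2^k$ for odd $k$ and $(k+2)/2^k$ for even $k$. We show that the Austrin--Mossel ratio can be achieved, over every alphabet and with no loss in lower order terms. Throughout, we write
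\[
N=k(d-1)+1 .
\]

\begin{theorem}[Main theorem]\label{thm:main}
Fix $d\ge2$ and $k$ with $N\ge5d$. There is a randomized algorithm that, given $\varepsilon>0$ and a Max-$k$-CSP instance $\calI$ over an alphabet of size $d$, outputs an assignment $x$ with
\[
\E[\val_\calI(x)]\ge\Bigl(\frac{k(d-1)+1}{d^k}-\varepsilon\Bigr)\OPT(\calI),
\]
in time polynomial in the size of $\calI$ and in $\log(1/\varepsilon)$.
\end{theorem}

The hypothesis is equivalent to $(k-5)(d-1)\ge4$. It holds for all $d$ when $k\ge9$, and for all $d\ge5$ when $k\ge6$. The case $d=2$ improves Bakshi's ratio to $(k+1)/2^k$.

To describe the hardness side for general $k$, write $k-1=jd+\ell$ with $0\le\ell<d$, and put
\begin{equation}\label{eq:Lambda}
D=k(d-1)-(\ell+1)(d-\ell-1),\qquad \Lambda=N+\ell(d-\ell)\,\frac{k(d-1)}{D}.
\end{equation}
The framework of~\cite{AM} shows that it is UG-hard to beat $\Lambda/d^k$ (Proposition~\ref{prop:hard}). If $\ell=0$ then $\Lambda=N$, so Theorem~\ref{thm:main} is optimal. For the other residues, we recover the term $\ell(d-\ell)$ by a second algorithm.

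\begin{theorem}\label{thm:second}
For every $d\ge2$ there is a constant $B_d$ such that, for each fixed $k\ge B_d$, Max-$k$-CSP over an alphabet of size $d$ has a randomized polynomial time $(\Lambda-B_d/k)/d^k$-approximation.
\end{theorem}

Let $\alpha^*(k,d)$ be the supremum of the ratios achievable in randomized polynomial time.

\begin{corollary}\label{cor:threshold}
Assume UGC and $\mathrm{NP}\not\subseteq\mathrm{BPP}$. If $k\equiv1\pmod d$ and $N\ge5d$, then
\[
\alpha^*(k,d)=\frac{k(d-1)+1}{d^k}.
\]
For each fixed $d$ and all $k\ge3$, we have $d^k\alpha^*(k,d)=k(d-1)+1+\ell(d-\ell)+O_d(1/k)$.
\end{corollary}

For $d\ge5$, the first statement covers every $k>1$ with $k\equiv1\pmod d$. For instance, $\alpha^*(d+1,d)=d^{1-d}$. For $d\le4$ it misses $(k,d)=(3,2)$, where the ratio $1/2$ is due to Zwick~\cite{Zwick}, and the four pairs $(5,2)$, $(7,2)$, $(4,3)$, $(5,4)$, which we do not settle. We also do not find the exact threshold when $\ell\ne0$, and we make no claim of optimality when $k\le d$. A proof of UGC has recently been announced~\cite{OAI}. We keep the hypothesis explicit, and our algorithms do not use it.

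Our analysis follows Bakshi's plan~\cite{Bak}: add noise to a Gaussian projection of the SDP vectors, and bound the probability of each clause through Mulgund's product inequality. Two new difficulties appear for $d>2$. The event that a variable takes a given value is no longer a half-space, and the SDP vectors of a variable can have very different lengths. Moreover, the desired bound is tight at pairwise independent solutions, so neither difficulty may cost even a lower order term. We partition Gaussian space into $d$ boxes of prescribed measures, and prove that their barycenters are well separated (Section~\ref{sec:tree}). This lets us normalize the SDP vectors, and compensate the values with long vectors by enlarging their boxes. The analysis of a clause then reduces to a scalar inequality.

\section{Preliminaries}

\paragraph{Constraint satisfaction problems.}
An instance $\calI$ has variables $x_1,\dots,x_n\in[d]=\{1,\dots,d\}$ and a list of predicates with nonnegative weights, each depending on at most $k$ variables. The value $\val_\calI(x)$ is the total weight of the predicates that accept $x$, and $\OPT(\calI)$ is the largest value. An $\alpha$-approximation outputs $x$ with $\E[\val_\calI(x)]\ge\alpha\OPT(\calI)$.

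\paragraph{Vectors and matrices.}
We write $\norm{\cdot}$ for the Euclidean norm of a vector and the operator norm of a matrix, and $\preceq$ for the semidefinite order. The standard basis of $\R^d$ is $\chi_1,\dots,\chi_d$, and $\one$ is the all-ones vector. Inequalities between vectors hold in each coordinate. A correlation matrix is a positive semidefinite matrix with unit diagonal.

\paragraph{Probability.}
Let $\gamma$ denote the standard Gaussian measure in any dimension, and $\Phi$ the distribution function of $Z\sim\Normal(0,1)$. The \emph{barycenter} of a set $K$ is the mean of $\gamma$ conditioned on $K$. Put $\iota(q)=\Phi'(\Phi^{-1}(q))$. The half-line $(-\infty,\Phi^{-1}(q)]$ has barycenter $-\iota(q)/q$, and its complement has barycenter $\iota(q)/(1-q)$.

\section{Background and Warm Up}\label{sec:warmup}

We pad each predicate with fresh variables so that its arity is exactly $k$. Following Trevisan~\cite{Tre}, we then replace it by one conjunction for each assignment that it accepts. Neither step changes the value of any assignment. So the instance is a list of clauses $C$ with weights $\lambda_C$, where $C$ requires $x_i=b_C(i)$ for each $i$ in a set $\supp(C)$ of size $k$.

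\paragraph{The relaxation.}
We use the SDP of~\cite{MM}, with the standard addition of a unit vector $\ee$:
\begin{equation}\label{eq:sdp}
\begin{aligned}
\text{maximize}\quad&\textstyle\sum_C\lambda_C\norm{z_C}^2\\
\text{subject to}\quad&\textstyle\norm{\ee}=1,\quad \sum_{a}v_{i,a}=\ee,\quad \ip{v_{i,a}}{v_{i,a'}}=0&&(i\in[n],\ a\ne a'),\\
&\ip{v_{i,b_C(i)}}{z_C}=\norm{z_C}^2,\quad \ip{v_{i,a}}{z_C}=0&&(i\in\supp(C),\ a\ne b_C(i)).
\end{aligned}
\end{equation}
An assignment gives a solution of the same value: set $v_{i,a}=\ee$ if $x_i=a$, set $z_C=\ee$ if $C$ is satisfied, and set all other vectors to zero. In any solution, the numbers $\mu_{i,a}=\norm{v_{i,a}}^2=\ip{v_{i,a}}{\ee}$ sum to $1$ over $a$. The score $p=\norm{z_C}^2$ of a clause satisfies $\ip{z_C}{\ee}=p$, and $p\le\mu_{i,b_C(i)}$ by Cauchy--Schwarz.

To obtain the ratio $\alpha$, it suffices to satisfy every clause with probability at least $\alpha p$. We prove such bounds in exact arithmetic. As in~\cite{Bak}, the $\varepsilon$ in Theorem~\ref{thm:main} only pays for solving the SDP and sampling in finite precision. Additive errors are harmless because $\OPT\ge d^{-k}\sum_C\lambda_C$.

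\paragraph{Where the ratio comes from.}
This paragraph is only motivation. Suppose that all $\mu_{i,a}$ equal $1/d$. Fix a clause and let $y_i=dv_{i,b_C(i)}-\ee$. Then $\norm{y_i}^2=d-1$, $y_i\perp\ee$, and $\ip{\ee+\sum_iy_i}{z_C}=Np$. By Cauchy--Schwarz, $\norm{\ee+\sum_iy_i}^2\ge N^2p$, that is,
\[
\frac2N\sum_{i<i'}\ip{y_i}{y_{i'}}\ge Np-1\ge\log(Np).
\]
So we look for a rounding in which the centered variables $d\cdot\one\{x_i=b_C(i)\}-1$ have covariances close to $\frac2N\ip{y_i}{y_{i'}}$. To first order, it would satisfy $C$ with probability at least $Np/d^k$. There is no slack at $Np=1$, so the higher order terms must be controlled exactly.

\paragraph{The hardness bound.}
With $j,\ell,D,\Lambda$ as in~\eqref{eq:Lambda}, put $c=\ell+1-d/2$. The polynomial
\begin{equation}\label{eq:poly}
\Pi(H)=d^2(H-j)(H-j-1)=(dH-k+c)^2-d^2/4
\end{equation}
is nonnegative on the integers. For $H\sim\mathrm{Bin}(k,1/d)$, direct calculation gives
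\begin{equation}\label{eq:polyvalues}
\E\,\Pi(H)=k(d-1)+c^2-d^2/4=D,\qquad \Pi(k)=(N+\ell)(N+\ell-d)=\Lambda D .
\end{equation}
In particular $D>0$ for $k\ge3$, since then $j+1<k$. The next proposition is a direct application of~\cite{AM}, in the manner of De and Mossel and of H\aa stad. The extremal distribution in its proof is classical; see~\cite{BP,BGP}.

\begin{proposition}\label{prop:hard}
Assume UGC, and let $k\ge3$, $d\ge2$ and $\varepsilon>0$. It is NP-hard to approximate Max-$k$-CSP over $[d]$ within $\Lambda/d^k+\varepsilon$.
\end{proposition}

\begin{proof}
Let $Y\in[d]^k$ have uniform, pairwise independent coordinates, and let $P$ be a predicate with $\Pr[P(Y)=1]>0$. Austrin and Mossel~\cite[Theorem~3.1]{AM} prove UG-hardness within $|P^{-1}(1)|/(d^k\Pr[P(Y)=1])+\varepsilon$. We let $P$ accept only $(1,\dots,1)$, so we need $\Pr[Y=(1,\dots,1)]=1/\Lambda$.

Let $H\sim\mathrm{Bin}(k,1/d)$, and give the points $j$, $j+1$ and $k$ the respective weights
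\[
\frac{\E[(j+1-H)(k-H)]}{k-j},\qquad \frac{\E[(H-j)(k-H)]}{k-j-1},\qquad \frac{\E\,\Pi(H)}{\Pi(k)}=\frac1\Lambda .
\]
They are nonnegative, because $\E[(H-s)(k-H)]=\frac{k(d-1)}d\bigl(\frac{k-1}d-s\bigr)$. By Lagrange interpolation, they define a random variable $H'$ with the same first two moments as $H$. Set a uniformly random set of $H'$ coordinates of $Y$ to $1$, and choose the others independently and uniformly from $\{2,\dots,d\}$. One coordinate equals $1$ with probability $1/d$, and two coordinates do with probability $1/d^2$. Hence $Y$ has the required properties.
\end{proof}

Corollary~\ref{cor:threshold} follows from this proposition and the two theorems.

\section{A Gaussian Inequality for Boxes}

We need lower bounds on the probability that a correlated Gaussian vector lies in a product of half-lines. Part (a) below extends Bakshi's orthant inequality~\cite{Bak} to arbitrary thresholds and means, by the same tilting argument, which originates in~\cite{Mul}. Part (b) gives an additional gain when the correlations are large. It is used only for Theorem~\ref{thm:second}.

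\begin{theorem}[Box inequality]\label{thm:box}
Let $K=K_1\times\dots\times K_L$ be a product of half-lines with measures $q_l\in(0,1)$, and let $m$ be its barycenter. Let $X\sim\Normal(\theta,R)$, where $R\succ0$ is a correlation matrix, and put
\[
Q(\alpha)=\tfrac12\norm{\alpha-m}^2+\ip\alpha\theta+\tfrac12\alpha^{\top}(R-I)\alpha .
\]
\begin{enumerate}
\item[(a)] We have $\log\Pr[X\in K]\ge\sum_l\log q_l+\min_{\alpha\in\R^L}Q(\alpha)$.
\item[(b)] If $\theta=0$, all $q_l\le2/3$, and $0.95I\preceq R\preceq\Gamma I$, then the bound in (a) still holds after adding $\norm{R-I}^2/(400\Gamma^3)$ to its right side.
\end{enumerate}
\end{theorem}

We use the following inequality of Mulgund~\cite[Section~4]{Mul}. It is a special case of work of Milman, Nakamura and Tsuji~\cite{MNT26}; see also~\cite{NT}.

\begin{lemma}[Centered product inequality]\label{lem:product}
Let $Y\sim\Normal(0,R)$ for a correlation matrix $R$. Let $g_1,\dots,g_L\colon\R\to[0,\infty)$ be bounded and log-concave, with $\E g_l(Z)>0$ and $\E Zg_l(Z)=0$. Then $\E\prod_lg_l(Y_l)\ge\prod_l\E g_l(Z)$.
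\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:box}]
Completing the square gives
\begin{equation}\label{eq:minQ}
\min Q=\tfrac12\norm m^2-\tfrac12(m-\theta)^{\top}R^{-1}(m-\theta).
\end{equation}

(a) After changing the signs of some coordinates, we may assume $K_l=(-\infty,z_l]$. For $b>0$, let
\[
F(b)=\min_{a\in\R}\ \log\int_{-\infty}^be^{ax}\,d\gamma(x).
\]
The integral is strictly convex in $a$ and tends to infinity as $|a|\to\infty$. So there is a unique minimizer $a(b)$, characterized by $\int_{-\infty}^bxe^{ax}\,d\gamma=0$, and it is smooth in $b$. For $a=a(b)$, integration by parts gives
\[
e^{ab}\Phi'(b)=\int_{-\infty}^b(a-x)e^{ax}\,d\gamma(x)=ae^{F(b)}.
\]
Hence $a(b)>0$ and $F'(b)=a(b)$. The choices $a=0$ and $a=1/b$ show that $F(b)\le\min(0,\log 2b)$. Therefore
\[
\Psi(b)=\sum_lF(b_l)-\tfrac12(b-z+\theta)^{\top}R^{-1}(b-z+\theta)
\]
attains its maximum over $(0,\infty)^L$ at some point $b^\star$. The gradient vanishes there, so $b^\star-z+\theta=Ra$, where $a_l=a(b_l^\star)$. Put $Y=X-\theta$, and apply Lemma~\ref{lem:product} to $g_l(x)=e^{a_lx}\one\{x\le b^\star_l\}$. Tilting by $a$ moves the mean of $Y$ to $Ra$, so
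\[
\Pr[X\in K]=\Pr[Y\le b^\star-Ra]=e^{-a^{\top}Ra/2}\,\E\prod_lg_l(Y_l)\ge e^{\Psi(b^\star)}.
\]
Now evaluate $\Psi$ at $b=z-m$, which is positive. The measure $e^{-m_lx}\one\{x\le b_l\}\,d\gamma(x)$ is $e^{m_l^2/2}$ times the translate of $\gamma|_{K_l}$ by $-m_l$. It has mean zero, so $F(b_l)=\log q_l+m_l^2/2$. By~\eqref{eq:minQ}, $\Psi(z-m)=\sum_l\log q_l+\min Q$.

(b) Let $V_l$ be the variance of $Z$ conditioned on $K_l$. This variance increases with $q_l$~\cite{Sam} and equals $0.4676\ldots$ at $q_l=2/3$, so $V_l\le0.47$. The density of $X$ with respect to $\gamma$ is $(\det R)^{-1/2}\exp(-x^{\top}(R^{-1}-I)x/2)$. Jensen's inequality for $\gamma$ conditioned on $K$ gives
\[
\log\Pr[X\in K]\ge\sum_l\log q_l+\min Q-\tfrac12\log\det R-\tfrac12\sum_lV_l\bigl((R^{-1})_{ll}-1\bigr).
\]
We have $(R^{-1})_{ll}\ge1$ and $\operatorname{tr}R=L$. So the last two terms are together at least $\sum_xg(x)$, summed over the eigenvalues $x$ of $R$, where
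\[
g(x)=-\tfrac12\log x-\tfrac{0.47}2(x^{-1}-1)+\tfrac{0.53}2(x-1).
\]
Here $g(1)=g'(1)=0$, and $g''(x)=(x-0.94)/(2x^3)\ge1/(200\Gamma^3)$ on $[0.95,\Gamma]$. Thus $g(x)\ge(x-1)^2/(400\Gamma^3)$.
\end{proof}

\section{Balanced Partitions of Gaussian Space}\label{sec:tree}

Call a probability vector $f\in(0,1)^d$ \emph{admissible} if, once its entries are sorted in increasing order, $f_a\le2(f_1+\dots+f_{a-1})$ for all $a\ge2$. Fix the constant $h=\sqrt{1.18}$.

\begin{lemma}[Balanced partition]\label{lem:tree}
For every admissible $f$, there is a partition of $\R^{d-1}$ into sets $K_1,\dots,K_d$ with $\gamma(K_a)=f_a$ and the following properties.
\begin{enumerate}
\item[(i)] Each $K_a$ confines some coordinates to half-lines with measures in $[1/3,2/3]$, and leaves the other coordinates free.
\item[(ii)] The barycenters $m_a$ of the sets $K_a$ span $\R^{d-1}$. There is a linear map $T\colon\R^{d-1}\to\one^\perp\subset\R^d$ with $\norm T\le1$ and $Tm_a=h(\chi_a-f)$ for all $a$.
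\end{enumerate}
\end{lemma}

\begin{proof}
We build a binary tree by Huffman's rule~\cite{Huf}. Start with $d$ leaves of masses $f_a$, and repeatedly join the two lightest trees, of masses $s\le s'$. We claim that always $s'\le2s$. All masses present after a join are at least the larger of the two masses joined. So every tree formed by an earlier join has mass at most $2s$. If $s'>2s$, then all trees except the lightest are single leaves. In sorted order, this means $s'=f_a$ and $s=f_1+\dots+f_{a-1}$ for some $a\ge2$, contrary to admissibility.

Thus each internal node $t$ gives a fraction $q_t\in[1/3,2/3]$ of its mass to its first child $t'$, and the rest to its second child $t''$. Index the coordinates of $\R^{d-1}$ by the internal nodes. A point $X$ defines a walk from the root, which moves from $t$ to $t'$ if $X_t\le\Phi^{-1}(q_t)$ and to $t''$ otherwise. Let $K_a$ be the set of points whose walk ends at the leaf $a$. Then $\gamma(K_a)=f_a$, and (i) holds.

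For (ii), note that $(\iota^2)''=2(\Phi^{-1})^2-2\ge-2$, and that $\iota^2$ has value $1/(2\pi)$ and derivative $0$ at $1/2$. For $q=1/2+s$ with $|s|\le1/6$, it follows that
\begin{equation}\label{eq:iota}
\iota(q)^2\ge\frac1{2\pi}-s^2\ge0.59\Bigl(\frac14-s^2\Bigr)=\frac{h^2}2q(1-q).
\end{equation}
Let $\xi\in\one^\perp$, and let $\xi(t)$ be the sum of $\xi_a$ over the leaves below $t$. With $q=q_t$, the square of the coordinate $t$ of $\sum_a\xi_am_a$ is
\[
\iota(q)^2\Bigl(\frac{\xi(t'')}{1-q}-\frac{\xi(t')}q\Bigr)^2\ge-2h^2\xi(t')\xi(t'')=h^2\bigl(\xi(t')^2+\xi(t'')^2-\xi(t)^2\bigr).
\]
Here we used~\eqref{eq:iota} and $(x-y)^2\ge-4xy$. The sum over $t$ telescopes, and $\xi(t)=0$ at the root. Hence $\norm{\sum_a\xi_am_a}\ge h\norm\xi$. So $\xi\mapsto\sum_a\xi_am_a$ is a bijection from $\one^\perp$ to $\R^{d-1}$, and $h$ times its inverse is a contraction $T$. This bijection sends $\chi_a-f$ to $m_a$, because $\sum_af_am_a=0$.
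\end{proof}

\paragraph{Tree rounding.}
Both algorithms have the following form. Choose a number $\tau$. For each variable $i$, choose an admissible $f_i$, and a linear map $A_i$ from $\R^{d-1}$ to the space of SDP vectors with $\norm{A_i}<1$. Let $K_{i,a}$, $m_{i,a}$ and $T_i$ be given by Lemma~\ref{lem:tree} for $f_i$. Sample independent standard Gaussian vectors $g,g_1,\dots,g_n$, put
\begin{equation}\label{eq:round}
X_i=A_i^{\top}(g+\tau\ee)+(I-A_i^{\top}A_i)^{1/2}g_i ,
\end{equation}
and let $x_i$ be the value $a$ with $X_i\in K_{i,a}$.

To analyze a clause $C$, rename variables and values so that $C$ requires $x_1=\dots=x_k=1$. Write $z=z_C$, $p=\norm z^2$, $\mu_i=\mu_{i,1}$ and $m_i=m_{i,1}$. Keep only the coordinates of $X_i$ that $K_{i,1}$ constrains, and restrict $A_i$ to these coordinates. The vector $m_i$ is supported on them. Let $A=(A_1\ \cdots\ A_k)$. The retained coordinates form a Gaussian vector with mean $\tau A^{\top}\ee$ and covariance
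\begin{equation}\label{eq:R}
R=I+A^{\top}A-\operatorname{diag}(A_1^{\top}A_1,\dots,A_k^{\top}A_k),
\end{equation}
which is a positive definite correlation matrix. By Theorem~\ref{thm:box}(a),
\begin{gather}
\log\bigl(d^k\Pr[C\text{ is satisfied}]\bigr)\ge\sum_{i=1}^k\log(df_{i,1})+\min_\alpha Q(\alpha),\label{eq:clause}\\
Q(\alpha)=\frac12\sum_{i=1}^k\bigl(\norm{\alpha_i-m_i}^2-\norm{A_i\alpha_i}^2\bigr)+\frac12\norm{A\alpha+\tau\ee}^2-\frac{\tau^2}2 .\label{eq:Q}
\end{gather}
Only one term of $Q$ couples different variables. We will bound it by
\begin{equation}\label{eq:tangent}
\tfrac12\norm W^2\ge\ip W{W'}-\tfrac12\norm{W'}^2
\end{equation}
for a suitable test vector $W'$.

\section{Algorithm and Analysis}

We now prove Theorem~\ref{thm:main} in the following clause-by-clause form.

\begin{theorem}\label{thm:clause}
Let $N\ge5d$. Algorithm~\ref{alg:main} satisfies each clause $C$ with probability at least $N\norm{z_C}^2/d^k$.
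\end{theorem}

The parameters are
\[
\kappa=\frac{2(d-1)}N<\frac25,\qquad \rho=\frac{2d}{h^2N}<0.34,\qquad \nu=\frac\rho{1-\rho},\qquad \tau=\sqrt{\frac2N}.
\]

\begin{mdframed}
\begin{algorithm}[Normalized tree rounding]\label{alg:main}\mbox{}
\begin{description}
\item[Input:] Weighted conjunctions of arity $k$ over $[d]$.
\item[Operations:]\mbox{}
\begin{enumerate}
\item Solve the SDP~\eqref{eq:sdp}. Let $\hat v_{i,a}=v_{i,a}/\norm{v_{i,a}}$. If $v_{i,a}=0$, let $\hat v_{i,a}$ be a new unit vector orthogonal to all other vectors.
\item Let $r_{i,a}=\sqrt d\,\norm{v_{i,a}}$ and $\bar r_i=\frac1d\sum_ar_{i,a}$. Apply Lemma~\ref{lem:tree} to
\[
f_{i,a}=\frac{1+\kappa(r_{i,a}-\bar r_i)}d .
\]
\item Let $A_i\alpha=\sqrt\rho\,\sum_a(T_i\alpha)_a\hat v_{i,a}$. Sample $X_i$ by~\eqref{eq:round}, and let $x_i$ be the value $a$ with $X_i\in K_{i,a}$.
\end{enumerate}
\item[Output:] The assignment $x\in[d]^n$.
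\end{description}
\end{algorithm}
\end{mdframed}

The vectors $\hat v_{i,1},\dots,\hat v_{i,d}$ are orthonormal, so $\norm{A_i}\le\sqrt\rho<1$. To check that $f_i$ is admissible, sort the values by $r_{i,a}$. Since $\sum_ar_{i,a}^2=d$, we have $\bar r_i\le1$ and $r_{i,a}^2\le d/(d-a+1)\le a$. So every $df_{i,a}$ lies between $1-\kappa\bar r_i\ge3/5$ and $1-\kappa\bar r_i+\frac25\sqrt a$. Admissibility follows from $\frac25\sqrt a\le\frac35(2a-3)$ for $a\ge2$.

Normalizing $v_{i,a}$ divides its correlation with $z_C$ by a factor proportional to $r_{i,a}$. The next lemma says that the choice of $f_{i,a}$ makes up for this. Put
\[
\psi(w)=2(w-1-\log w)\ge0 .
\]

\begin{lemma}[Scalar inequality]\label{lem:scalar}
Let $N\ge5d$. Let $r_1,\dots,r_d\ge0$ have mean $\bar r$ and mean square $1$, and suppose $r=r_1>0$. Put $s=r-\bar r$ and $\sigma^2=1-\bar r^2$. For $0<w\le\sqrt{N/d}$, the quantity
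\[
G=\frac2\kappa\log(1+\kappa s)+2w-1-\nu(w-1)^2-(1+\nu)\Bigl(\frac{4s(w-1)}N+\frac{4(d-1)\sigma^2}{N^2}\Bigr)
\]
satisfies $G\ge1+2\log(wr)-\psi(wr)/(N-1)$.
\end{lemma}

\begin{proof}
We first show that unequal lengths create a surplus:
\begin{equation}\label{eq:surplus}
\frac2\kappa\log(1+\kappa s)-2\log r\ge\sigma^2 .
\end{equation}
Write $1+\kappa s=\kappa r+(1-\kappa)(1+y)$, where $y=\kappa(1-\bar r)/(1-\kappa)\in[0,1-\bar r]$. By concavity of the logarithm and $\log(1+y)\ge2y/(2+y)$, the left side of~\eqref{eq:surplus} is at least
\[
\frac{2(1-\kappa)}\kappa\log(1+y)\ge\frac{4(1-\bar r)}{3-\bar r}\ge1-\bar r^2 .
\]

Next, let $\omega(w)=\psi(w)/(w-1)^2=\int_0^1\frac{2t\,dt}{1-t+tw}$. The integral shows that $\omega(w)$ decreases and $w\,\omega(w)$ increases in $w$. Put $U=\sqrt{N/d}$, $\omega=\omega(U)$ and $\omega'=\omega N/(N-1)$. We claim that
\begin{equation}\label{eq:margin}
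\frac{\omega'-\nu}{(1+\nu)(1+\omega')}=\frac{\omega'}{1+\omega'}-\rho>\frac{4(d-1)}{N^2}.
\end{equation}
Both $U^2\omega/(1+\omega)$ and $U^2\omega/(1+\omega)^2$ increase with $U$. Since $U\ge\sqrt5$ and $\omega(\sqrt5)=0.5646\ldots$, they are at least $1.80$ and $1.15$, respectively. Also,
\[
\frac{\omega'}{1+\omega'}=\frac\omega{1+\omega-1/N}\ge\frac\omega{1+\omega}+\frac\omega{N(1+\omega)^2}.
\]
Therefore
\[
U^2\Bigl(\frac{\omega'}{1+\omega'}-\rho-\frac{4(d-1)}{N^2}\Bigr)\ge1.80-\frac2{1.18}-\frac{2.85-4/d}N\ge0.105-\frac{2.85-4/d}{5d}.
\]
The last fraction is at most $2.85^2/80<0.102$ for every $d$. This proves~\eqref{eq:margin}.

Finally, let $S=G-1-2\log(wr)+\psi(wr)/(N-1)$. We have $\psi(w)\ge\omega\cdot(w-1)^2$ and
\[
\psi(wr)=\psi(w)+\psi(r)+2(w-1)(r-1).
\]
Together with~\eqref{eq:surplus}, these give
\[
S\ge\sigma^2+(\omega'-\nu)(w-1)^2-\frac{2\xi}N(w-1)-\frac{4(1+\nu)(d-1)\sigma^2}{N^2},
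\]
where
\[
\xi=2(1+\nu)s-\frac N{N-1}(r-1)=\Bigl(2(1+\nu)-\frac N{N-1}\Bigr)s+\frac N{N-1}(1-\bar r).
\]
The vector $(r_a-\bar r)_a$ has sum zero and squared norm $d\sigma^2$, so $|s|\le\sqrt{d-1}\,\sigma$. Also $0\le1-\bar r\le\sigma$. Both coefficients in the last expression for $\xi$ are nonnegative, so $|\xi|\le2(1+\nu)\sqrt{d-1}\,\sigma$. Minimizing over $w$ and using~\eqref{eq:margin}, we obtain
\[
S\ge\sigma^2\Bigl(1-\frac{4(d-1)}{N^2}\cdot\frac{(1+\nu)(1+\omega')}{\omega'-\nu}\Bigr)\ge0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:clause}]
We use the notation of~\eqref{eq:clause}, and may assume $p>0$. Put $u=\sqrt{Np}$ and $w_i=u/r_{i,1}$. Since $p\le\mu_i$, we have $0<w_i\le\sqrt{N/d}$.

Fix $\alpha$, and let $y_i=T_i\alpha_i/h\in\one^\perp$. By Lemma~\ref{lem:tree} and the choice of $\rho$,
\[
\tfrac12\norm{\alpha_i-m_i}^2\ge\frac d{N\rho}\norm{y_i-(\chi_1-f_i)}^2,\qquad \tfrac12\norm{A_i\alpha_i}^2=\frac dN\norm{y_i}^2 .
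\]
Apply~\eqref{eq:tangent} with $W=A\alpha+\tau\ee$ and $W'=\tau uz/p$. We have $\norm{W'}^2=2$. The SDP constraints give $\ip{\hat v_{i,1}}z=p/\sqrt{\mu_i}$ and $\ip{\hat v_{i,a}}z=0$ for $a\ne1$. Hence $\ip W{W'}=2u/N+(2d/N)\sum_iw_iy_{i,1}$, and
\begin{equation}\label{eq:split}
Q(\alpha)\ge\frac{2u-1}N-1+\frac dN\sum_{i=1}^k\Bigl[\frac1\rho\norm{y_i-(\chi_1-f_i)}^2-\norm{y_i}^2+2w_iy_{i,1}\Bigr].
\end{equation}

The variables are now decoupled, so we drop the index $i$. Let $\chi=\chi_1-\one/d$ and $\delta=f-\one/d$, and write $y=\chi-\delta+\zeta$. Since $y_1=\ip y\chi$, the bracket in~\eqref{eq:split} equals
\[
2w\ip{\chi-\delta}\chi-\norm{\chi-\delta}^2+\frac1\nu\norm\zeta^2+2\ip\zeta{(w-1)\chi+\delta}.
\]
The last two terms sum to at least $-\nu\norm{(w-1)\chi+\delta}^2$. Using $\norm\chi^2=1-1/d$ and $\ip\chi\delta=\delta_1$, we see that the bracket is at least
\[
\Bigl(1-\frac1d\Bigr)\bigl(2w-1-\nu(w-1)^2\bigr)-(1+\nu)\bigl(2\delta_1(w-1)+\norm\delta^2\bigr).
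\]
In the notation of Lemma~\ref{lem:scalar}, $\delta_1=\kappa s/d$, $\norm\delta^2=\kappa^2\sigma^2/d$ and $df_1=1+\kappa s$. So $\log(df_1)$ plus $d/N$ times the bracket is at least $\kappa G/2$.

For every variable, the product $wr$ in the lemma equals $u$. Since $k\kappa/2=(N-1)/N$, combining~\eqref{eq:clause}, \eqref{eq:split} and Lemma~\ref{lem:scalar} gives
\[
\log\bigl(d^k\Pr[C\text{ is satisfied}]\bigr)\ge\frac{2u-1}N-1+\frac{N-1}N(1+2\log u)-\frac{\psi(u)}N=2\log u .
\]
As $u^2=Np$, this is the claimed bound. Summing it over the clauses proves Theorem~\ref{thm:main}.
\end{proof}

\section{The Remaining Arities}

We prove Theorem~\ref{thm:second}. In this section $d$ is fixed, $k$ is sufficiently large, and implied constants depend only on $d$. With $c$ as in~\eqref{eq:poly}, put $M=k(d-1)+c$. Then $M^2=\Lambda D+d^2/4$, and each of $D$, $M$ and $\Lambda$ is $k(d-1)+O(1)$.

The gain over $N$ comes from the fact that the number $H$ of true literals in a clause is an integer. Let $y_{i,a}=dv_{i,a}-\ee$ and $y_C=\sum_{i\in\supp(C)}y_{i,b_C(i)}$. We add to the SDP the constraints
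\begin{equation}\label{eq:extra}
\norm{y_C+c\ee}^2-d^2/4\ge\Lambda D\norm{z_C}^2 .
\end{equation}
For an integral solution the left side is $\Pi(H)$, so they are valid by~\eqref{eq:polyvalues}. Normalizing the vectors would destroy this information, so the second algorithm uses them as they are.

\begin{mdframed}
\begin{algorithm}[Linear tree rounding]\label{alg:second}
Solve~\eqref{eq:sdp} with the constraints~\eqref{eq:extra}. Let $\eta=\sqrt{2/D}$ and $\beta_{i,a}=d\mu_{i,a}-1$. Apply the tree rounding~\eqref{eq:round} with
\[
\tau=0,\qquad f_{i,a}=\frac1d\Bigl(1+\frac{2\ell}D\beta_{i,a}\Bigr),\qquad A_im_{i,a}=\frac{\eta\,y_{i,a}}{df_{i,a}} .
\]
\end{algorithm}
\end{mdframed}

Each $f_i$ is within $O(1/k)$ of uniform, and hence admissible. The map $A_i$ is well defined: up to scaling, the only linear relation among the $m_{i,a}$ is $\sum_af_{i,a}m_{i,a}=0$, and we have $\sum_ay_{i,a}=0$. By Lemma~\ref{lem:tree}, every $\alpha$ equals $\sum_a\xi_am_{i,a}$ with $\xi=T_i\alpha/h$. So $A_i\alpha$ is a combination of $v_{i,1},\dots,v_{i,d}$ whose coefficients are linear in $\alpha$ and of size $O(\norm\alpha/\sqrt k)$. In particular, $\norm{A_i}=O(k^{-1/2})$.

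\begin{proof}[Proof of Theorem~\ref{thm:second}]
Fix a clause with $p>0$, in the notation of~\eqref{eq:clause}. Write $\beta_i=\beta_{i,1}$, $y_i=y_{i,1}$, $y=y_C$ and $u=\sqrt{\Lambda p}$. We will show that
\begin{equation}\label{eq:goal}
\log\bigl(d^k\Pr[C\text{ is satisfied}]\bigr)\ge2\log u-O(k^{-2}).
\end{equation}
This gives the ratio $(1-O(k^{-2}))\Lambda/d^k$, as required.

\emph{Preliminary estimates.}
Let $E=R-I$. By~\eqref{eq:R}, $\norm A^2\le\norm E+O(1/k)$. Also $\norm A^2\le\sum_i\norm{A_i}^2=O(1)$, so $0.95I\preceq R\preceq O(1)I$. By Theorem~\ref{thm:box}(b), we may add $c_0\norm E^2$ to the right side of~\eqref{eq:clause}, for some $c_0=c_0(d)>0$.

Let $\ip{\phi_i}{\alpha_i}$ be the coefficient of $v_{i,1}$ in $A_i\alpha_i$, and let $t_i=A_i^{\top}\ee$. Write $\phi$ and $t=A^{\top}\ee$ for the concatenations of these vectors. Then $\norm{\phi_i}=O(k^{-1/2})$, $\norm\phi=O(1)$ and $\norm t\le\norm A$. The SDP constraints give
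\[
A_i^{\top}z=p\phi_i,\qquad A_i^{\top}y_i=(1+\beta_i)\phi_i-t_i,\qquad \ip{y_i}\ee=\beta_i,\qquad \norm{y_i}^2=d-1+(d-2)\beta_i .
\]
Put $m_i'=df_{i,1}m_i$, so that $A_im_i'=\eta y_i$. Then $\eta\beta_i=\ip{m_i'}{t_i}$ and $\norm{m_i'}=O(1)$, so $\sum_i\beta_i^2=O(k\norm A^2)$. Consequently,
\begin{equation}\label{eq:bias}
\norm{m-m'}^2=O\Bigl(\frac{\norm A^2}k\Bigr),\qquad \sum_i\log(df_{i,1})\ge\frac{2\ell}D\sum_i\beta_i-O\Bigl(\frac{\norm A^2}k\Bigr).
\end{equation}

\emph{The test vector.}
Since $\ip{y+c\ee}z=Mp$, we can write $y+c\ee=Mz+y^\perp$ with $y^\perp\perp z$. Constraint~\eqref{eq:extra} says exactly that $\norm{y^\perp}^2\ge d^2(1-p)/4$. Let $y^\circ$ be $y^\perp$ scaled by a factor in $[0,1]$ so that $\norm{y^\circ}^2=d^2(1-p)/4$. Put
\[
W=\eta(y+c\ee),\qquad W'=\eta\Bigl(\frac Muz+y^\circ\Bigr).
\]
Using $p=u^2/\Lambda$ and $M^2=\Lambda D+d^2/4$, we get
\begin{equation}\label{eq:test}
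\ip W{W'}-\tfrac12\norm{W'}^2\ge\frac1D\Bigl(\frac{M^2(2u-1)}\Lambda+\frac{d^2(1-p)}4\Bigr)=2u-1+\frac{d^2}{4D}-\frac{d^2(u-1)^2}{4D\Lambda}.
\end{equation}

\emph{Minimizing $Q$.}
Write $\alpha=m'+\zeta$, so that $A\alpha=\eta y+A\zeta$. Then
\begin{align*}
\tfrac12\norm{A\alpha}^2&=\tfrac12\norm{W+A\zeta}^2-\frac{c^2+2c\sum_i\beta_i}D-\eta c\ip\zeta t,\\
\tfrac12\sum_i\norm{A_i\alpha_i}^2&=\frac{k(d-1)+(d-2)\sum_i\beta_i}D+\eta\sum_i\ip{\zeta_i}{(1+\beta_i)\phi_i-t_i}+O\Bigl(\frac{\norm\zeta^2}k\Bigr).
\end{align*}
We bound $\frac12\norm{W+A\zeta}^2$ by~\eqref{eq:tangent} and~\eqref{eq:test}, and use $\norm{\alpha-m}^2\ge\frac12\norm\zeta^2-\norm{m-m'}^2$. Recall that $k(d-1)+c^2-d^2/4=D$ and $2c+d-2=2\ell$. So the terms in $\sum_i\beta_i$ cancel against~\eqref{eq:bias}, and
\[
\sum_i\log(df_{i,1})+Q(\alpha)\ge2(u-1)+\frac15\norm\zeta^2+\ip\zeta\Delta-O\Bigl(\frac{(u-1)^2}{k^2}+\frac{\norm A^2}k\Bigr),
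\]
where
\[
\Delta=\eta\Bigl[\Bigl(\frac{Mu}\Lambda-1\Bigr)\phi+A^{\top}y^\circ+(1-c)t-(\beta_i\phi_i)_{i=1}^k\Bigr].
\]
The first vector in the bracket has norm $O(|u-1|+1/k)$, and each of the other three has norm $O(\norm A)$. The terms involving $\zeta$ sum to at least $-\frac54\norm\Delta^2$. Restoring the gain $c_0\norm E^2$, we conclude that
\[
\log\bigl(d^k\Pr[C\text{ is satisfied}]\bigr)\ge2\log u+\psi(u)+c_0\norm E^2-O\Bigl(\frac{(u-1)^2}k+\frac{\norm E}k+\frac1{k^2}\Bigr).
\]
The integral formula for $\omega$ gives $\psi(u)\ge(u-1)^2/\max(1,u)$, and $u\le\sqrt\Lambda=O(\sqrt k)$. So $\psi(u)$ absorbs the first error term when $k$ is large. Finally, $c_0\norm E^2-O(\norm E/k)\ge-O(k^{-2})$. This proves~\eqref{eq:goal}.
\end{proof}

\end{document}
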